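\documentclass[12pt,a4paper]{article}

\usepackage{amsmath, amsfonts, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title{On the Noether number of groups\\ with small element orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In characteristic zero, the polynomial invariants of a finite group $G$ of bounded exponent are generated in degree at most a fixed power of $\log|G|$, in every representation. For an arbitrary finite group, the Noether number is bounded by a quasi-polynomial function of the largest Noether number of an abelian subgroup.
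\end{abstract}

\section{Introduction}

Let $G$ be a finite group acting linearly on a finite dimensional vector space $W$. We write $\beta(G,W)$ for the least $d$ such that the invariants of degree at most $d$ generate all polynomial invariants. The Noether number $\beta(G)$ is the supremum of $\beta(G,W)$ over all $W$. It depends on the base field only through its characteristic \cite{knop}. In this paper the characteristic is zero, so we work over $\C$. We denote by $m(G)$ the largest order of an element of $G$, and by $\log$ the logarithm to base $2$.

Noether \cite{noether} proved that $\beta(G)\le |G|$. Equality holds only for cyclic groups \cite{schmid}, and the groups that come close to it were studied in \cite{DH} and \cite{CzD:large}. Cziszter \cite{Cz} determined the $p$-groups with $\beta(G)\ge |G|/p$. Heged\H us, Mar\'oti and Pyber \cite{HMP} showed that $|G|/\beta(G)$ is bounded exactly when $G$ has a cyclic subgroup of bounded index. These results suggest that a large Noether number is always caused by an element of large order. For an abelian group $A$ a strong form of this is known. Here $\beta(A)$ is the Davenport constant, and a theorem of van Emde Boas and Kruyswijk (see \cite[Section~5.5]{GHK}) gives
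\begin{align}\label{abelian}
\beta(A)\le m(A)\,(1+\log|A|).
\end{align}
For an arbitrary group, the monotonicity of $\beta$ on subgroups \cite{schmid} yields
\[ \beta(G)\ \ge\ \alpha(G):=\max\{\beta(A): A\le G \text{ abelian}\}\ \ge\ m(G),\]
and it is asked in \cite{HMP} whether $\beta(G)$ is bounded by a fixed power of $\alpha(G)$. We prove the following analogue of \eqref{abelian} for all finite groups:

\begin{theorem}\label{main}
There is an absolute constant $c$ such that for every non-trivial finite group $G$, with $m=m(G)$, we have
\begin{align}\label{main1}
\beta(G)\le (2\log|G|)^{(2\log m)^c}
\end{align}
and
\begin{align}\label{main2}
\alpha(G)\le\beta(G)\le \alpha(G)^{4(2\log m)^c}.
\end{align}
\end{theorem}

Thus for groups of bounded exponent Noether's bound $|G|$ can be replaced by a power of $\log |G|$, and $\beta(G)$ is polynomial in $\alpha(G)$. Since $m\le\alpha(G)$, the bound \eqref{main2} is quasi-polynomial in $\alpha(G)$ for all finite groups. We do not obtain an absolute exponent in \eqref{main2}, so the question of \cite{HMP} in its original form remains open.

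For solvable groups a quasi-polynomial bound follows easily by applying \eqref{abelian} along the derived series. The obstacle lies in the non-abelian chief factors, which are direct powers of simple groups. Already for the direct power $A_5^n$ every solvable subgroup has index exponential in $n$, and the published bounds for $\beta(A_5^n)$ known to us are exponential as well. Most of the paper is devoted to this case:

\begin{theorem}\label{powers}
If a non-trivial finite group $G$ embeds in a direct product of groups of order at most $k$, then
\[\beta(G)\le \bigl(k\, m(G)\log|G|\bigr)^{215(\log k)^3}.\]
In particular, for every fixed finite group $K$ the Noether number of $K^n$ is bounded by a polynomial in $n$.
\end{theorem}

The proof is analytic. We show that $\beta(G)$ is small if every vector $w$ in a unitary representation is close to a vector $u$ such that the function $g\mapsto\re\bra gw,u\ket$ is maximal on a subgroup fixing $u$, and is noticeably smaller everywhere else. We then construct $u$ by averaging $w$ over a suitable subgroup.

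Section~\ref{Sec:subdirect} collects what we need about subdirect products. In Section~\ref{Sec:reduction} we derive Theorem~\ref{main} from Theorem~\ref{powers} and an auxiliary estimate for $p$-groups. That estimate is proved in Section~\ref{Sec:invariant}, together with the analytic criterion just described. Section~\ref{Sec:powers} verifies the criterion for the groups of Theorem~\ref{powers}. The classification of finite simple groups is used in Section~\ref{Sec:reduction}, and through the $2$-generation of simple groups in Lemma~\ref{exchange}.

\section{Some preliminaries on subdirect products}\label{Sec:subdirect}

All groups are finite, and $H^g$ stands for $g^{-1}Hg$. A group is \emph{semisimple} if it is a direct product, possibly empty, of non-abelian simple groups. A subgroup of a direct product is \emph{subdirect} if it projects onto each factor.

\begin{lemma}[Scott \cite{scott}]\label{scott}
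Let $J$ be a subdirect subgroup of a direct product of non-abelian simple groups. Call two factors equivalent if the projections of $J$ onto them have the same kernel. Then $J$ is a direct product of simple groups, one for each equivalence class. The group belonging to a class projects isomorphically onto the factors in that class, and trivially onto the others.
\end{lemma}

A group is \emph{monolithic} if it has a unique minimal normal subgroup, its \emph{monolith}. The monolith is either abelian or semisimple. For a real number $k\ge1$ let $\cC_k$ be the class of groups that embed in a direct product of groups of order at most $k$. For $k<2$ it contains only the trivial group. For $k\ge 2$ let $\cC'_k\subseteq\cC_k$ be the class obtained by requiring in addition that each factor of order greater than $k/2$ be monolithic with non-abelian monolith. Both classes are closed under taking subgroups.

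For a non-trivial group $G\in\cC'_k$ we always fix an embedding
\begin{align}\label{embedding}
G\le G_1\times\dots\times G_s
\end{align}
of this kind, with projections $\pi_i$. We call the index $i$ \emph{large} if $|G_i|>k/2$, and then write $S_i$ for the monolith of $G_i$. A proper subgroup of $G_i$ has order at most $k/2$, so we may assume that \eqref{embedding} is subdirect. After omitting superfluous factors, the kernels of the projections onto $G_1\times\dots\times G_i$ decrease strictly with $i$. Hence we may also assume that $s\le\log|G|$.

\begin{lemma}\label{layers}
Let $k\ge2$.

{\rm (i)} Every $G\in\cC_k$ has an abelian normal subgroup $A$ with $G/A\in\cC'_k$.

{\rm (ii)} Every $G\in\cC'_k$ has a semisimple normal subgroup $N$, with simple factors of order at most $k$, such that $G/N\in\cC_{k/2}$.
\end{lemma}

\begin{proof}
(i) A group with two minimal normal subgroups embeds in the product of two proper quotients. Hence $G$ embeds in a product of monolithic groups of order at most $k$. Let $A$ be the intersection of $G$ with the product of those monoliths which are abelian.

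(ii) Let $N$ be the intersection of $G$ with the product of the $S_i$. For large $i$ the group $\pi_i(N)$ is normal in $G_i$, so it is $1$ or $S_i$. Now apply Lemma~\ref{scott}.
\end{proof}

Let $\diam(G)$ be the least integer $\Delta\ge1$ such that, for every generating set, each element of $G$ has length at most $\Delta$ as a word in the generators and their inverses. Estimates of the following kind are due to Babai and Seress \cite{BS}, and much finer ones can be found in \cite{EMST}. We include the short proofs of the crude forms that we use.

\begin{lemma}\label{diam}
{\rm (i)} If $N\triangleleft G$ then $\diam(G)\le4\diam(N)\diam(G/N)$.

{\rm (ii)} If $A\ne1$ is abelian then $\diam(A)\le m(A)\log|A|$.

{\rm (iii)} If $T_1,\dots,T_q$ are non-abelian simple groups of order at most $k$, where $q\ge 1$, then $\diam(T_1\times\dots\times T_q)\le(2qk)^3$.
\end{lemma}

\begin{proof}
(i) The cosets of $N$ have representatives of length at most $\diam(G/N)$, so the Schreier generators of $N$ have length at most $2\diam(G/N)+1$.

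(ii) Every generating set contains a generating set of size at most $\log|A|$.

(iii) We may assume that $q\ge2$. Fix $i$. For each $j\ne i$ some element of length at most $k^2$ has a non-trivial $i$th coordinate and a trivial $j$th coordinate. Suppose that $y,z$ have length at most $\ell$ and non-trivial $i$th coordinates. Then for some $t$ of length at most $k$ the commutator $[y,z^t]$ has a non-trivial $i$th coordinate. It is trivial in every coordinate where $y$ or $z$ is, and its length $\ell'$ satisfies $\ell'+2k\le4(\ell+2k)$. After at most $\lceil\log q\rceil$ rounds of pairing we obtain an element $1\ne z\in T_i$ whose length $\ell$ satisfies $\ell+2k\le4q^2(k^2+2k)\le 8q^2k^2$. Each element of $T_i$ is a product of at most $k$ conjugates of $z$, and each conjugate has length at most $\ell+2k$.
\end{proof}

\begin{corollary}\label{diamC}
If $G\in\cC_k$ and $x\ge\max\{4,k,m(G),\log|G|\}$, then $\diam(G)\le x^{12\log k}$.
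\end{corollary}

\begin{proof}
This is trivial for $1\le k<2$. By Lemmas~\ref{layers} and~\ref{diam}, passing from $\cC_{k/2}$ to $\cC_k$ costs a factor of at most $16\cdot x^2\cdot(2x^2)^3\le x^{12}$.
\end{proof}

For the rest of this section let $G\in\cC'_k$ be embedded as in \eqref{embedding}. The \emph{support} of a subgroup $H\le G$ is the set of those $i$ for which $\pi_i(H)\ne1$.

\begin{definition}
A \emph{strip} is a non-abelian simple subgroup $D\le G$ such that every $i$ in its support is large and $\pi_i(D)$ is one of the simple direct factors of $S_i$. A \emph{block of rank $r\ge1$} is a product of $r$ pairwise commuting strips with the same support. A \emph{block system} is a product, possibly empty, of blocks with pairwise disjoint supports.
\end{definition}

A block system is the direct product of its constituent strips, which are its minimal normal subgroups. Hence its decomposition into blocks is unique. The strips of a block project onto distinct factors of $S_i$, so the rank is at most $\log k$. A $G$-conjugate of a block is a block with the same support and rank. Strips can exist only if $k\ge60$.

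The next two lemmas will be applied in Lemma~\ref{family2}.

\begin{lemma}\label{exchange}
Let $X\ne X'$ be blocks with the same support $B$ and the same rank $r$. Then there is a block $Y$, each element of which is a product of at most $k^{10}$ elements of $X\cup X'$, such that either

{\rm (i)} $Y$ has support $B$ and rank $r+1$, or

{\rm (ii)} the support of $Y$ is a subset of $B$ of size at most $|B|/2$.
\end{lemma}

\begin{proof}
Some constituent strip $E$ of $X'$ is not a constituent of $X$. If $E$ centralises $X$, take $Y=XE$. Otherwise let $D$ be a constituent of $X$ that does not commute with $E$, and put $J=\bra D,E\ket$. Consider the sets of simple factors
\[\Omega_D=\{\pi_i(D):i\in B\},\qquad \Omega_E=\{\pi_i(E):i\in B\},\]
regarded as subgroups of $G_1\times\dots\times G_s$. Both sets have $|B|$ elements, and they intersect because $[D,E]\neq 1$. The group $J$ is subdirect in the product of the members of $\Omega_D\cup\Omega_E$, so Lemma~\ref{scott} applies.

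A factor belongs to $\Omega_D$ exactly when $D$ is not in the kernel of the projection onto it. Thus $\Omega_D$ is a union of equivalence classes, and so is $\Omega_E$. If $\Omega_D$ were a single class, we would have $\Omega_D=\Omega_E$ and $D=J=E$, which is false. So $\Omega_D$ contains a class of size at most $|B|/2$. The corresponding simple factor $Y$ of $J$ is a strip satisfying (ii).

It remains to bound $\diam(J)$. If we identify a member of $\Omega_D$ with $D$, then the projection onto it becomes a retraction $J\to D$. Such a retraction is determined by its restriction to $E$. Since $E$ is generated by two elements \cite{AG}, there are at most $k^2$ classes in $\Omega_D$. Similarly, the members of $\Omega_E\setminus\Omega_D$ all give the retraction $J\to E$ that is trivial on $D$, so they form at most one class. By Lemma~\ref{diam}(iii) we get $\diam(J)\le(2(k^2+1)k)^3\le k^{10}$.
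\end{proof}

\begin{lemma}\label{descent}
Let $M$ be a block system and let $M\triangleleft L\le G$. If $L$ contains no strip whose support is disjoint from that of $M$, then $L/M\in\cC_{k/2}$.
\end{lemma}

\begin{proof}
The group $L\cap\prod_i\pi_i(M)$ contains $M$ and is semisimple by Lemma~\ref{scott}. So it has the form $M\times M_1$. Each $\pi_i(M_1)$ lies in the centre of $\pi_i(M)$, which is trivial. Therefore $M_1=1$, and $L/M$ embeds in $\prod_i\pi_i(L)/\pi_i(M)$.

Suppose that the $i$th factor of this product has order greater than $k/2$. Then $i$ is large, $\pi_i(L)=G_i$ and $\pi_i(M)=1$. Put $N_j=L\cap\ker\pi_j$ and $B=\{j:N_j=N_i\}$. As $M\le N_i$, the set $B$ is disjoint from the support of $M$. We shall find in $L$ a strip with support $B$, which is a contradiction.

A proper subgroup of $N_i$ has index greater than $k$ in $L$. So for $j\notin B$ we have $N_j\not\le N_i$, whence $\pi_i(N_j)\ge S_i$. If the images under $\pi_i$ of two normal subgroups of $L$ contain the perfect group $S_i$, then so does the image of their commutator, and hence that of their intersection. It follows that $N=L\cap\bigcap_{j\notin B}N_j$ satisfies $\pi_i(N)\ge S_i$. Moreover $N\cap N_i=1$, so $\pi_i$ is injective on $N$. Let $D\le N$ be the preimage of a simple factor of $S_i$. For $j\in B$ the equality $N_j=N_i$ induces an isomorphism $G_i\to\pi_j(L)$. Hence $j$ is large, $\pi_j(L)=G_j$, and $\pi_j(D)$ is a simple factor of $S_j$. Thus $D$ is a strip with support $B$.
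\end{proof}

\section{Reduction of Theorem~\ref{main} to Theorem~\ref{powers}}\label{Sec:reduction}

We use two inequalities valid for any normal subgroup $N\triangleleft G$:
\begin{align}\label{reduction}
\beta(N)+\beta(G/N)-1\ \le\ \beta(G)\ \le\ \beta(N)\,\beta(G/N).
\end{align}
The first is \cite[Theorem~1.2]{CzD:lower} and the second is due to Schmid \cite{schmid}. Since $\beta(C_p)-1=p-1\ge\log p$, the first one implies that
\begin{align}\label{lower}
\beta(H)>\log|H|\qquad\text{for every solvable group } H\neq 1.
\end{align}
All implied constants in this section are absolute. The next lemma combines known results.

\begin{lemma}\label{series}
Let $G\ne1$ have exponent $e$, and put $t=\log e$. Then:

{\rm (i)} $G$ has a subnormal series with $O(t^3)$ factors, each of which is semisimple or of prime power order;

{\rm (ii)} $\log|T|=O(t^3)$ for each non-abelian composition factor $T$ of $G$;

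{\rm (iii)} $t=O((\log m(G))^6)$.
\end{lemma}

\begin{proof}
(i) Write $e=\prod p^{a_p}$ with all $a_p\ge1$, and let $H$ be a solvable section of $G$. Its $p$-length $l_p(H)$ is at most $2a_p+1$, by Hall and Higman \cite{HH} for odd $p$ and by Bryukhanova \cite{bry} for $p=2$.

The Fitting height of $H$ is at most $\sum_p l_p(H)$, as we see by induction on $|H|$. Indeed, if $H\ne1$ is not monolithic, then it embeds in the product of two proper quotients. If it is monolithic, then its Fitting subgroup equals $O_{p',p}(H)$ for some $p$, and factoring it out lowers $l_p$ by one. So the Fitting height of $H$ is at most $3t$.

By Khukhro and Shumyatsky \cite[Corollary~1.2]{KS}, the group $G$ has a normal series whose factors are alternately solvable and semisimple, where the number of semisimple factors is at most the largest Fitting height of a solvable subgroup. So there are at most $3t$ semisimple and $3t+1$ solvable factors. Each solvable factor can be refined into at most $3t$ nilpotent factors, and each of these into at most $t$ factors of prime power order.

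(ii) We go through the classification, ignoring the finitely many sporadic groups and the Tits group. If $A_n$ is a section of $G$, then every odd prime up to $n$ divides $e$, so $n=O(t)$ by Chebyshev's estimate. This settles the alternating groups. Let $T$ be of Lie type, with untwisted rank $r$ and field parameter $q$, so that $\log|T|=O(r^2\log q)$. If $r>8$ then the Weyl group of $T$ involves $A_{\lfloor r/2\rfloor}$, whence $r=O(t)$. Furthermore $T$ is a Suzuki group or contains $\mathrm{SL}_2(q)$ or $\mathrm{PSL}_2(q)$. In each case it has an element of order at least $(q-1)/2$, whence $\log q=O(t)$.

(iii) Let $a\le\log m(G)$ be the largest number of distinct primes dividing the order of an element. By Moret\'o \cite[Theorem~A]{moreto} the number of primes dividing $|G|$ is $O(a^4\log a+1)$. Each $p^{a_p}$ is at most $m(G)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (assuming Theorem~\ref{powers})]
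Take the series of Lemma~\ref{series}(i), and note that $m\le 2^t$. A factor of prime power order has Noether number at most $2m(\log|G|)^3\le(2\log|G|)^{t+3}$, by Lemma~\ref{pgroup} below. A semisimple factor belongs to $\cC_k$ with $\log k=O(t^3)$. By Theorem~\ref{powers} its Noether number is at most $(2\log|G|)^{O(t^{12})}$. Now \eqref{reduction} gives
\[\beta(G)\le(2\log|G|)^{O(t^{15})},\]
and \eqref{main1} follows from Lemma~\ref{series}(iii).

To deduce \eqref{main2}, put $\alpha=\alpha(G)\geq 2$. Let $P\neq 1$ be a Sylow $p$-subgroup of $G$, and let $A$ be a maximal abelian normal subgroup of $P$, of order $p^a$. Then $|P|\le p^{a(a+1)/2}$ by \cite[III.7.3]{huppert}, so $\log|P|\le(\log|A|)^2\le\alpha^2$ by \eqref{lower}. At most $m\le\alpha$ primes divide $|G|$. Hence $2\log|G|\le2\alpha^3\le\alpha^4$.
\end{proof}

\begin{remark}
Applying \eqref{lower} to the largest Sylow subgroup gives $\beta(G)\ge(\log|G|)/m(G)$. So for groups of bounded exponent \eqref{main1} is best possible apart from the value of the power.
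\end{remark}

\begin{remark}
Suppose that $G$ has a subnormal series of length $h$ in which each factor is abelian, or of prime power order, or a member of $\cC_k$. The same proof, together with \eqref{abelian}, bounds $\beta(G)$ by a power of $\alpha(G)$ that depends only on $h$ and $k$. No restriction on the element orders is needed here.
\end{remark}

\section{Invariant theoretic estimates}\label{Sec:invariant}

Let $W$ be a $G$-module and let $V=W^*$ be the space of linear forms in $\C[W]$. We let $G$ act on $\C[W]$ from the left. The \emph{Hilbert ideal} $I$ is the ideal of $\C[W]$ generated by the homogeneous invariants of positive degree. Let $b(G,W)$ be the top degree of $\C[W]/I$. The Reynolds operator shows that
\begin{align}\label{b_beta}
\beta(G,W)\le b(G,W)+1
\end{align}
(see \cite{CzD:lower}). For any $v_1,\dots,v_d,y_1,\dots,y_d\in V$ we have
\begin{align}\label{congruence}
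\sum_{g\in G}\ \prod_{i=1}^d(v_i+gy_i)\equiv|G|\,v_1\cdots v_d\pmod I.
\end{align}
Indeed, after expanding the product, the terms belonging to a non-empty set $U$ of indices add up to a multiple of the invariant $\sum_g g\prod_{i\in U}y_i$. A similar expansion, due to Benson, underlies the proof of the Noether bound in \cite{fogarty}.

We use \eqref{congruence} twice. The first application supplies the auxiliary estimate needed in Section~\ref{Sec:reduction}. It is modelled on Olson's group algebra argument \cite{olson} for abelian $p$-groups.

\begin{lemma}\label{pgroup}
If $P$ has order $p^n>1$ and exponent $m$, then $\beta(P)\le n^3m+1$.
\end{lemma}

\begin{proof}
By the theorem of Jennings \cite{jennings}, the augmentation ideal of $\mathbb F_pP$ has nilpotency index $l=1+(p-1)\sum_jjd_j$. Here $p^{d_j}=|D_j:D_{j+1}|$, where $D_j=\prod_{ip^h\ge j}\gamma_i(P)^{p^h}$ and $\gamma_i(P)$ is the lower central series (see \cite[Chapters~11 and~12]{DDMS}). We have $D_j=1$ for $j>nm/p$, so $l\le n^2m$.

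Passing to a direct summand of $W$ does not increase $b(P,W)$. So we may assume that $V=\C\otimes\Lambda$ for a free $\Z P$-module $\Lambda$ of finite rank. Let $\Gamma$ be the additive subgroup of $\C[W]/I$ generated by the products of $d$ elements of $\Lambda$. It is finitely generated and torsion-free, and it spans the component of degree $d$. Applying \eqref{congruence} $l$ times, each time with $y_i=-v_i$, gives
\[|P|^l\,v_1\cdots v_d\equiv\sum_{g_1,\dots,g_l\in P}\ \prod_{i=1}^d\bigl((1-g_l)\cdots(1-g_1)v_i\bigr)\pmod I.\]
If all $v_i$ lie in $\Lambda$, then each of the $d$ factors on the right lies in $p\Lambda$. Hence $p^{nl}\Gamma\subseteq p^d\Gamma$, which forces $\Gamma=0$ when $d>nl$. Now use \eqref{b_beta}.
\end{proof}

The second application needs some notation. A \emph{unitary $G$-module} is a finite dimensional $G$-module $V$ with an invariant Hermitian inner product, which we take to be linear in the first argument. For $w\in V$ and $H\le G$ let
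\[w_H=\frac1{|H|}\sum_{h\in H}hw\]
be the orthogonal projection of $w$ onto the fixed space $V^H$. If $M\le H$ then $w_H=(w_M)_H$, and therefore
\begin{align}\label{pythagoras}
\|w_M\|^2-\|w_H\|^2=\|w_M-w_H\|^2\le\max_{h\in H}\|w_M-hw_M\|^2.
\end{align}
When $w$ is fixed, we put
\[\delta_H(g)=\re\bra w-gw,w_H\ket=\|w_H\|^2-\re\bra gw,w_H\ket\qquad(g\in G).\]
This function vanishes on $H$.

\begin{definition}\label{margin}
Let $0<\theta\le1$. We say that $G$ \emph{has margin $\theta$} if for every unitary $G$-module $V$, every $w\in V$ and every $\eta>0$ there is a subgroup $H\le G$ such that
\[\|w-w_H\|\le\eta\qquad\text{and}\qquad\delta_H(g)\ge(\theta\eta)^2\quad\text{for all } g\in G\setminus H.\]
\end{definition}

\begin{proposition}\label{analytic}
If $G\ne1$ has margin $\theta$, then $\beta(G)\le2^{18}\,\theta^{-4}(\log|G|)^2$.
\end{proposition}

\begin{proof}
Let $W$ be a $G$-module and let $d=b(G,W)$. As $\ln(6|G|)\le\frac52\log|G|$, it is enough by \eqref{b_beta} to derive a contradiction from the assumption
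\begin{align}\label{large_d}
\sqrt d\ge192\,\theta^{-2}\ln(6|G|).
\end{align}
Take a non-zero linear functional $\varphi$ on $\C[W]_d$ that vanishes on $I\cap\C[W]_d$, and put $f(v)=\varphi(v^d)$ for $v\in V$. The $d$th powers of linear forms span $\C[W]_d$, so $f$ is a non-zero homogeneous polynomial function of degree $d$ on $V$. By \eqref{congruence} it has the mean value property
\begin{align}\label{mean}
\sum_{g\in G}f(v+gy)=|G|\,f(v)\qquad(v,y\in V).
\end{align}

Choose an invariant inner product on $V$, and a unit vector $w$ at which $|f|$ attains its maximum on the unit sphere. We rescale $f$ so that $f(w)=1$. If $y\perp w$ and $\|y\|\le d^{-1/2}$, then $|f(w+y)|\le(1+1/d)^{d/2}\le2$. The Schwarz lemma, applied on the complex line through $y$, gives for these $y$ the estimate
\begin{align}\label{schwarz}
|f(w+y)-1|\le3\sqrt d\,\|y\|.
\end{align}

Let $H$ be the subgroup given by Definition~\ref{margin} for $w$ and $\eta=1/2$. Put $u=w_H$ and $a_g=\bra gu,w\ket$. Then $3/4\le\|u\|^2\le1$ and $|a_g|\le1$. We have $a_g=\|u\|^2$ for $g\in H$, whereas
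\[\re a_g=\|u\|^2-\delta_H(g^{-1})\le\|u\|^2-\theta^2/4\qquad\text{for } g\notin H.\]
Set $t=1/(12\sqrt d)$ and $R=1+t\|u\|^2$. By \eqref{large_d} we have $t\le\theta^2/4$ and $dt\theta^2/16\ge\ln(6|G|)$. We can write $w+tgu=(1+ta_g)(w+y_g)$ with $y_g\perp w$ and $\|y_g\|\le2t$. So \eqref{schwarz} yields
\[f(w+tgu)=(1+ta_g)^d(1+\varepsilon_g),\qquad|\varepsilon_g|\le1/2.\]
For $g\in H$ the real part of this number is at least $R^d/2$. For $g\notin H$, using $R^2\le2$, we get
\[|1+ta_g|^2\le R^2-t\theta^2/2+t^2\le R^2(1-t\theta^2/8),\]
and consequently
\[|f(w+tgu)|\le\tfrac32R^d\exp(-dt\theta^2/16)\le\frac{R^d}{4|G|}.\]
Taking real parts in \eqref{mean} with $v=w$ and $y=tu$, we obtain $|G|\ge R^d/4$. On the other hand $R^d\ge(1+3t/4)^d\ge\exp(dt/2)\ge6|G|$, a contradiction.
\end{proof}

\section{Subgroups of direct products}\label{Sec:powers}

We shall find the subgroup $H$ of Definition~\ref{margin} in stages. At each stage we choose a subgroup $M$ by balancing the length of $w_M$ against a weight that rewards large subgroups. The main point is to choose the weight so that no other conjugate of $M$ is nearly as good as $M$.

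\begin{definition}\label{family}
A \emph{weighted family} in $G$ is a set $\cF$ of subgroups, closed under conjugation and containing $1$, together with a conjugation invariant function $\mu:\cF\to[0,\infty)$ such that $\mu(1)=0$.

Given a vector $w$ in a unitary $G$-module and a number $\lambda>0$, we call $M\in\cF$ \emph{optimal} if it maximises
\[\Phi(M)=\|w_M\|^2+\lambda\mu(M).\]
The family is \emph{isolating} if for all such $w$ and $\lambda$, every optimal $M$ and every conjugate $M'\ne M$ of $M$ we have
\begin{align}\label{isolation}
\|w_{M'}\|^2\le\|w_M\|^2-\lambda.
\end{align}

A pair of subgroups $M\triangleleft L$ of $G$ with $M\in\cF$ is \emph{saturated} if there is no $M'\in\cF$ with $M\le M'\le L$ and $\mu(M')\ge\mu(M)+1$.
\end{definition}

\begin{proposition}\label{step}
Let $(\cF,\mu)$ be an isolating family in $G$, and let $\mu_0\ge1$ be an upper bound for $\mu$. Assume that $\diam(L)\le\Delta$ for all $L\le G$, and that $L/M$ has margin $\theta$ for every saturated pair $M\triangleleft L$. Then $G$ has margin $\theta/(16\Delta\sqrt{\mu_0})$.
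\end{proposition}

\begin{proof}
Given $V$, $w$ and $\eta$, put
\[\lambda=\frac{\eta^2}{4\mu_0},\qquad\varepsilon=\frac{\sqrt\lambda}{2\Delta}=\frac{\eta}{4\Delta\sqrt{\mu_0}},\]
and let $M$ be optimal. From $\Phi(M)\ge\Phi(1)$ we get $\|w-w_M\|\le\eta/2$. For $g\in G$ put $z_g=w_M-(gw)_M$. Since $(gw)_M=gw_{M^g}$, we have
\begin{align}\label{two_terms}
2\delta_M(g)=2\re\bra z_g,w_M\ket=\|z_g\|^2+\bigl(\|w_M\|^2-\|w_{M^g}\|^2\bigr).
\end{align}
By \eqref{isolation} the expression in parentheses is at least $\lambda$, unless $g$ normalises $M$, in which case it is zero.

Let $L$ be the subgroup generated by all $g$ with $\delta_M(g)<\varepsilon^2$. It contains $M$. As $2\varepsilon^2<\lambda$, we see from \eqref{two_terms} that each of these generators normalises $M$ and satisfies $\|w_M-gw_M\|=\|z_g\|<\sqrt2\,\varepsilon$. Hence $M\triangleleft L$, and the triangle inequality gives
\[\|w_M-gw_M\|\le\sqrt2\,\varepsilon\Delta<\sqrt\lambda\qquad\text{for all } g\in L.\]
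If $M'\in\cF$ and $M\le M'\le L$, then $\|w_M\|^2-\|w_{M'}\|^2<\lambda$ by \eqref{pythagoras}. The optimality of $M$ now implies that $\mu(M')<\mu(M)+1$. Thus the pair $M\triangleleft L$ is saturated.

We apply Definition~\ref{margin} to the $L/M$-module $V^M$, the vector $w_M$ and the number $\varepsilon/4$. This gives a subgroup $H$ with $M\le H\le L$ such that $\|w_M-w_H\|\le\varepsilon/4$ and
\[\delta_H(g)=\re\bra w_M-gw_M,w_H\ket\ge(\theta\varepsilon/4)^2\qquad\text{for } g\in L\setminus H.\]
In particular $\|w-w_H\|\le\eta$. If $g\notin L$, then $\delta_M(g)\ge\varepsilon^2$, while $\|z_g\|^2\le2\delta_M(g)$ by \eqref{two_terms}. Therefore
\begin{align*}
\delta_H(g)=\re\bra z_g,w_H\ket&=\delta_M(g)-\re\bra z_g,w_M-w_H\ket\\
&\ge\delta_M(g)-\frac\varepsilon4\sqrt{2\delta_M(g)}\ \ge\ \frac{\varepsilon^2}2.
\end{align*}
So $\delta_H(g)\ge(\theta\varepsilon/4)^2$ for all $g\notin H$, as required.
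\end{proof}

We need one isolating family for each of the two kinds of layer in Lemma~\ref{layers}. In the abelian case we compare two subgroups with their product and their intersection, much as in the measuring argument of Chermak and Delgado \cite{ChD}.

\begin{lemma}\label{family1}
Let $A$ be an abelian normal subgroup of $G$. The subgroups $M$ of $A$, with the weight $\mu(M)=(\log|M|)^2$, form an isolating family. For every saturated pair $M\triangleleft L$ the group $L/M$ embeds in $G/A$.
\end{lemma}

\begin{proof}
Let $M$ be optimal and let $M'\ne M$ be a conjugate. Decompose $w$ into its components in the eigenspaces of $A$. Then $\|w_M\|^2$ is the sum of the squared lengths of the components whose character is trivial on $M$. Considering one character at a time, we find that
\[\|w_{MM'}\|^2+\|w_{M\cap M'}\|^2\ge\|w_M\|^2+\|w_{M'}\|^2.\]
Put $a=\log|M|$ and $j=\log|M:M\cap M'|\ge1$. Then
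\[\mu(MM')+\mu(M\cap M')=(a+j)^2+(a-j)^2\ge\mu(M)+\mu(M')+2.\]
Together these give
\[2\Phi(M)\ge\Phi(MM')+\Phi(M\cap M')\ge\Phi(M)+\Phi(M')+2\lambda,\]
which implies \eqref{isolation}. Finally, if $L\cap A$ is strictly larger than $M$, then $\mu(L\cap A)\ge\mu(M)+1$. So a saturated pair has $L\cap A=M$.
\end{proof}

In the non-abelian case the projections onto $V^M$ and $V^{M'}$ need not commute, and the above argument fails. We use Lemma~\ref{exchange} instead, with a weight that rewards both of its outcomes. Let $1\ne G\in\cC'_k$ be embedded as in \eqref{embedding}, and put $\kappa=k^{21}$. A block $X$ with support $B$ and rank $r$ receives the weight
\begin{align}\label{weight}
\mu(X)=\kappa^{\,r+\log k\,\cdot\,\log(s/|B|)}\ \ge1.
\end{align}
The weight of a block system is the sum of the weights of its blocks. Since $r\le\log k$, in both cases of Lemma~\ref{exchange} we have
\begin{align}\label{gain}
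\mu(Y)\ge\kappa\,\mu(X).
\end{align}
For the same reason every block system $M$ satisfies
\begin{align}\label{mu0}
\mu(M)\le s\,\kappa^{\,\log k\,\cdot\,(1+\log s)}=s\,(2s)^{21(\log k)^2}.
\end{align}

\begin{lemma}\label{family2}
The block systems of $G$, with the weight \eqref{weight}, form an isolating family. For every saturated pair $M\triangleleft L$ we have $L/M\in\cC_{k/2}$.
\end{lemma}

\begin{proof}
If $L$ contains a strip $D$ whose support is disjoint from that of $M$, then $MD$ is a block system of weight at least $\mu(M)+1$. So the second claim follows from Lemma~\ref{descent}.

For the first claim, let $M$ be optimal, and suppose that \eqref{isolation} fails for some $M'=M^g\ne M$. Then $M\ne1$, so $k\ge60$. Let $X_1,\dots,X_q$ be the blocks of $M$ that are not normalised by $g$, and let $M_0$ be the product of the other blocks. Thus
\[M=M_0X_1\cdots X_q,\qquad M'=M_0X_1^g\cdots X_q^g.\]
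Put $v=w_{M_0}$ and $\nu=\sum_j\mu(X_j)\ge1$. From $\Phi(M)\ge\Phi(M_0)$, the failure of \eqref{isolation}, and \eqref{pythagoras} we get
\[\|v-w_M\|^2\le\lambda\nu,\qquad\|v-w_{M'}\|^2\le\lambda\nu+\lambda\le2\lambda\nu.\]
Hence every $h\in M\cup M'$ satisfies $\|v-hv\|\le\sqrt{8\lambda\nu}$.

Let $Y_j$ be the block given by Lemma~\ref{exchange} for the pair $X_j,X_j^g$. Its support lies in that of $X_j$, so $M''=M_0Y_1\cdots Y_q$ is a block system. By \eqref{gain} we have $\mu(M'')\ge\mu(M_0)+\kappa\nu$.

After inserting identity elements, we can write each element of $Y_j$ as $a_1b_1\cdots a_\ell b_\ell$, where $\ell=\lfloor k^{10}\rfloor$, $a_i\in X_j$ and $b_i\in X_j^g$. The groups $\bra X_j,X_j^g\ket$ have disjoint supports, so they commute with each other, and such words for different $j$ can be multiplied letter by letter. It follows that each element of $Y_1\cdots Y_q$ is a product of $2\ell$ elements of $M\cup M'$, however large $q$ is. Since $M_0$ fixes $v$, we conclude from \eqref{pythagoras} that
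\[\|v\|^2-\|w_{M''}\|^2\le(2\ell)^2\cdot8\lambda\nu\le32k^{20}\lambda\nu.\]
As $\kappa>32k^{20}+1$, this gives
\[\Phi(M'')\ge\|v\|^2+\lambda\mu(M_0)+(\kappa-32k^{20})\lambda\nu>\|v\|^2+\lambda\mu(M)\ge\Phi(M),\]
contrary to the optimality of $M$.
\end{proof}

\begin{proposition}\label{has_margin}
If $G\in\cC_k$ and $x\ge\max\{4,k,m(G),\log|G|\}$, then $G$ has margin $x^{-51(\log k)^3}$.
\end{proposition}

\begin{proof}
We keep $x$ fixed and consider only groups $G$ with $m(G)\le x$ and $\log|G|\le x$. These conditions pass to sections. We use induction on $\lfloor\log k\rfloor$. For $k<2$ the group is trivial and has margin $1$. Let $k\ge2$, and suppose that the groups in $\cC_{k/2}$ have margin $\theta=x^{-51(\log k-1)^3}$. By Corollary~\ref{diamC} we may take $\Delta=x^{12\log k}$ in Proposition~\ref{step} for any group in $\cC_k$.

First let $1\neq G\in\cC'_k$. We use the family of Lemma~\ref{family2}. Since $s\le x$, by \eqref{mu0} we may take $\mu_0=x^{44(\log k)^2}$. Then $16\Delta\sqrt{\mu_0}\le x^{36(\log k)^2}$, so $G$ has margin $\theta x^{-36(\log k)^2}$.

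Now let $G\in\cC_k$. We take $A$ as in Lemma~\ref{layers}(i) and use the family of Lemma~\ref{family1}, with $\mu_0=x^2$. For a saturated pair we have $L/M\in\cC'_k$, so the previous case applies to $L/M$. As $16\Delta\sqrt{\mu_0}\le x^{15(\log k)^2}$, the group $G$ has margin $\theta x^{-51(\log k)^2}$. It remains to note that $(\log k-1)^3+(\log k)^2\le(\log k)^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{powers}]
Since $G\ne1$, both $k$ and $m(G)$ are at least $2$. So Proposition~\ref{has_margin} applies with $x=k\,m(G)\log|G|$. By Proposition~\ref{analytic} we obtain
\[\beta(G)\le2^{18}\,x^{204(\log k)^3}\,x^2\le x^{215(\log k)^3}.\]
For $G=K^n$ we take $k=|K|$, and then $x\le n|K|^3$.
\end{proof}

\begin{remark}
We have not tried to optimise the constants. Each layer of the group costs a power of $\log|G|$ in our argument, so an absolute exponent in \eqref{main2} would need a way of treating many layers at once. A natural test case is the order of growth of $\beta(K^n)$ for a fixed $K\ne1$. By \eqref{reduction} it is at least linear in $n$, and we do not know whether it is always linear. We also leave open whether Theorems~\ref{main} and~\ref{powers} hold in every characteristic not dividing $|G|$, as both estimates of Section~\ref{Sec:invariant} require characteristic zero.
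\end{remark}

\end{document}
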